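\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\so}{\mathsf{o}}
\DeclareMathOperator{\Val}{Val}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\glob}{glob}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Av}{Av}
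\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\spn}{span}

\begin{document}
\title{The module of quaternionic area measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n$, the module of smooth area measures on $\HH^n$ invariant under $Sp(n)$ or $Sp(n)Sp(1)$ is determined. The underlying algebras of invariant valuations are presented by explicit generators and relations. Wannerer's description of the module of unitarily invariant area measures is a special case of the construction.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a compact group of rotations of a euclidean space that is transitive on the unit sphere. By a theorem of Alesker \cite{A07}, the space $\Val^G$ of continuous, translation-invariant, $G$-invariant valuations has a finite basis $\phi_1,\dots,\phi_k$. Consequently there is an additive kinematic formula
$$\int_G \vol(K+gL)\,dg=\sum_{i,j}c_{ij}\,\phi_i(K)\,\phi_j(L)$$
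for convex bodies $K,L$. Bernig and Fu \cite{BF06} showed that the constants are encoded in the convolution algebra $\Val^G$. The local versions of this formula involve the space $\Area^G$ of invariant smooth area measures, which Wannerer \cite{W1} made into a module over $\Val^G$.

For $G=U(n)$ both structures are known. Fu \cite{F06} presented $\Val^{U(n)}$ by two generators and two relations. The main theorem of \cite{W1} presents $\Area^{U(n)}$ as a module with two generators and two relations, read off from the Taylor series of $(1+tx+sx^2)^{-1}$ and its square. The local kinematic formulas followed in \cite{W2,B19}, and Knoerr \cite{K26} recently characterized $\Area^G$ axiomatically for all transitive $G$. The valuation algebra is also known for $SU(n)$, $G_2$, $Spin(7)$ and $Spin(9)$, see \cite{B09,B11,KW}.

Much less is known for the remaining connected transitive groups $Sp(n)$, $Sp(n)U(1)$ and $Sp(n)Sp(1)$. Bernig \cite{B12} computed the dimensions of the spaces of invariant valuations. The algebra was found for $Sp(1)$ in \cite{B09q} and for $Sp(2)Sp(1)$ by Bernig and Solanes \cite{BS}, who note that even a Hadwiger-type theorem is missing for $n=3$. To our knowledge, neither the algebra nor the module has been determined for any $n\ge3$.

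In this article we extend the main theorem of \cite{W1} to quaternionic spaces of every dimension. Sections~\ref{sec2} and~\ref{sec3} realize the module structure as multiplication in an explicit algebra. The resulting Theorem~\ref{thm_model} covers $U(n)$ and $Sp(n)$ at once, and for $U(n)$ it gives back the theorem of \cite{W1} (Remark~\ref{rem_unitary}). The quaternionic case is worked out in Section~\ref{sec4}. Valuations are graded by the codimension of their degree of homogeneity.

\begin{theorem*}
For every $n\geq1$ the algebra $\Val^{Sp(n)Sp(1)}$ is generated by eight valuations $t,u,w,a_0,d,b_0,c,a_1$ of degrees $1,2,3,3,4,4,4,5$. The ideal of relations is generated by the ten identities
\begin{equation}\label{eq_ten}
\begin{gathered}
a_0^2=-2uc,\qquad a_0b_0=3wc,\qquad b_0^2=\tfrac12dc,\qquad a_0a_1=\tfrac12(d-u^2)c,\\
b_0a_1=uwc,\qquad a_1^2=-6w^2c,\qquad ca_0=cb_0=ca_1=c^2=0,
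\end{gathered}
\end{equation}
and by the coefficients of $\lambda^{-j}$, $j\ge n+2$, in four explicit algebraic functions of $\lambda$.
\end{theorem*}

The four functions are listed in Theorem~\ref{thm_spsp}. The next result is the counterpart of Wannerer's theorem. In it, $\cV'$ is the algebra defined by \eqref{eq_ten} alone, and $\cA'$ is the $\cV'$-algebra written out in Proposition~\ref{prop_A'}. Neither depends on $n$.

\begin{theorem*}
The module $\Area^{Sp(n)Sp(1)}$ has eight generators, and for $n\ge5$ no fewer suffice. There is an isomorphism
$$\Area^{Sp(n)Sp(1)}\cong\big(\Val^{Sp(n)Sp(1)}\otimes_{\cV'}\cA'\big)/(p_n,p_{n+1},p_{n+2},p_{n+3}),$$
where the $p_k$ are the coefficients of the series \eqref{eq_pseries}.
\end{theorem*}

For the smallest of the three groups we obtain the following (Theorem~\ref{thm_sp}).

\begin{theorem*}
The algebra $\Val^{Sp(n)}$ is generated by three valuations and three symmetric $3\times3$ matrices of valuations, subject to the relations \eqref{eq_V} and to relations obtained from three explicit series. The module $\Area^{Sp(n)}$ has $35$ generators, and for $n\geq4$ no fewer suffice. Its relations are Taylor coefficients of a single function.
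\end{theorem*}

The group $Sp(n)U(1)$ is covered by taking circle invariants in the last theorem; we give no separate presentation for it. The lists of relations are not claimed to be minimal. The modules for $SU(n)$ and the exceptional groups are not computed here.

\section{Valuations and area measures}\label{sec2}

\subsection{Results from valuation theory}

Let $V$ be a euclidean space of dimension $N\geq2$ with unit sphere $S$. We follow the notation of \cite{W1}. Thus $\cK^{sm}$ is the set of smooth convex bodies of positive curvature, $h_K$ is the support function, and $\Val^{sm}$ is the convolution algebra of smooth translation-invariant valuations. The space $\Area$ consists of the maps $\Psi(K,U)$ obtained by integrating a smooth translation-invariant form over the part of the normal cycle of $K$ that lies above $U\subset S$. We use three groups of known facts.

\begin{enumerate}
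\item[(a)] The valuations $\phi_L=\vol(\,\cdot+L)$, $L\in\cK^{sm}$, span a dense subspace of $\Val^{sm}$ \cite{A01}. If $G$ is transitive on $S$, then $\Val^G\subset\Val^{sm}$ is finite-dimensional. The Fourier transform exchanges the degrees of homogeneity $k$ and $N-k$, and it identifies convolution with the Alesker product \cite{A07,BF06}. Hence our presentations hold for either product.
\item[(b)] $\Area$ is a continuous $\Val^{sm}$-module with $\phi_L*\Psi=\Psi(\,\cdot+L)$. The map $\glob\Psi=\Psi(\,\cdot\,,S)$ is a module homomorphism, and $\Val^{sm}=\RR\vol\oplus\glob\Area$. The first variation $\delta\phi=\phi*S_{N-1}$ satisfies $\frac{d}{d\varepsilon}\big|_0\phi(K+\varepsilon L)=\int h_L\,d(\delta\phi(K))$ \cite{W1}. Taking $L=K$ shows that $\ker\delta$ consists of the constant valuations.
\item[(c)] If all the measures $\Psi(K,\cdot)$ have their centroid at the origin, then $\Psi$ lies in the image of $\delta$ \cite[Theorem 1]{B19}.
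\end{enumerate}

\subsection{Area measures as double forms}

Let $\cF(V)$ be the algebra of smooth sections of $\Lambda(T^*S\otimes\RR^2)$. An orthonormal frame $(E_\mu)$ on $S$ gives anticommuting generators $\theta_{1\mu},\theta_{2\mu}$, to which we assign degree $\frac12$. The words even and odd refer to the exterior degree. Put
$$\theta_a=\sum_\mu\theta_{a\mu}E_\mu,\qquad t=\langle\theta_1,\theta_2\rangle,\qquad D_a=\sum_\mu\theta_{a\mu}\nabla_{E_\mu}\qquad(a=1,2).$$
We write $\int F$ for the integral over $S$ of the coefficient of $t^{N-1}/(N-1)!$ in $F$. The $D_a$ are odd derivations, and $\int D_aF=0$ by the divergence theorem. Let $v$ denote the point of $S$, let $p\in V$ be fixed, and let $\epsilon$ be skew with $\epsilon_{12}=1$. The Gauss formula gives
\begin{equation}\label{eq_gauss}
D_at=0,\qquad D_a\langle p,v\rangle=\langle p,\theta_a\rangle,\qquad D_a\langle p,\theta_b\rangle=-\epsilon_{ab}\,t\,\langle p,v\rangle .
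\end{equation}

The group $SL_2$ acts on the index $a$, and $\cA(V)$ denotes its algebra of invariants. A pair $\eta=(\eta_1,\eta_2)$ of odd elements is a \emph{spinor} if it transforms like $(\theta_1,\theta_2)$. For odd pairs $\eta,\eta'$ and even $F,F'$ we set $DF=(D_1F,D_2F)$ and
\begin{gather*}
[\eta,\eta']=\eta_1\eta_2'-\eta_2\eta_1'=[\eta',\eta],\qquad \dv\eta=\tfrac12(D_1\eta_2-D_2\eta_1),\\
\Pi F=tF+\dv DF,\qquad \{F,F'\}=[DF,DF'].
\end{gather*}
These operations commute with $SL_2$. The Leibniz rule reads
\begin{equation}\label{eq_leibniz}
\begin{aligned}
\dv(F\eta)&=\tfrac12[DF,\eta]+F\dv\eta,\\
\Pi(FF')&=F\,\Pi F'+F'\,\Pi F-tFF'+\{F,F'\}.
\end{aligned}
\end{equation}
In particular $\int F\,\Pi F'=\int F'\,\Pi F$, and $\Pi(FF')=F\,\Pi F'$ if $DF=0$.

\begin{lemma}\label{lem_closed}
If $F\in\cA(V)$, then $D\Pi F=0$.
\end{lemma}
\begin{proof}
By \eqref{eq_gauss}, $D_1^2=-tL$, where $L\in\mathfrak{sl}_2$ sends $\theta_2$ to $\theta_1$ and $\theta_1$ to $0$. By equivariance, $D_1D_2+D_2D_1$ also lies in $t\cdot\mathfrak{sl}_2$. Hence $\Pi F=tF+D_1D_2F$ and $D_1\Pi F=tD_1F-tLD_2F=0$. Equivariance gives $D_2\Pi F=0$.
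\end{proof}

For $t=1$ these are the relations of the Lie superalgebra $\mathfrak{osp}(1|2)$, and $\Pi$ is a familiar projection onto invariants, cf.\ \cite{G00}.

If $K\in\cK^{sm}$, then $\Pi h_K=\sum r_{\mu\mu'}\theta_{1\mu}\theta_{2\mu'}$, where $r=\nabla^2h_K+h_K\,\mathrm{id}$ is the differential of the inverse Gauss map. For $F\in\cA(V)$ define
$$\Psi_F(K,U)=\int 1_U\,F\,e^{\Pi h_K}.$$
A closely related description of dual area measures by forms is due to Bernig \cite{B19}.

\begin{proposition}\label{prop_model}
The map $F\mapsto\Psi_F$ is an isomorphism $\cA(V)\to\Area$. If $\phi^\flat$ is defined by $\delta\phi=\Psi_{\phi^\flat}$, then
$$\vol^\flat=1,\qquad \phi*\Psi_F=\Psi_{\phi^\flat F},\qquad(\glob\Psi_F)^\flat=\Pi F.$$
\end{proposition}
\begin{proof}
An area measure is determined by its values on $\cK^{sm}$. Parametrize the normal cycle by $S$. Then the densities of smooth area measures are exactly the linear combinations of minors of $r$ with smooth coefficients. The same is true of the top coefficients of $Fe^{\Pi h_K}$ for $F\in\cF(V)$. Since $e^{\Pi h_K}$ is $SL_2$-invariant, $F$ may be replaced by its invariant part. This proves surjectivity.

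By the first fundamental theorem for $SL_2$, each fiber of $\cA(V)$ is generated by the elements $\theta_{1\mu}\theta_{2\mu'}+\theta_{1\mu'}\theta_{2\mu}$. Every positive definite $r$ occurs at a given point, so the fiber is spanned by the values of the $e^{\Pi h_K}$. The pairing given by the top coefficient is invariant and nondegenerate, hence nondegenerate on invariants. This proves injectivity.

Clearly $\Psi_1=S_{N-1}$ and $\phi_L^\flat=e^{\Pi h_L}$. So the second formula holds for $\phi_L$, and by continuity for all $\phi$. Finally, by Lemma~\ref{lem_closed},
$$\frac{d}{d\varepsilon}\Big|_0\glob\Psi_F(K+\varepsilon L)=\int Fe^{\Pi h_K}\,\Pi h_L=\int h_L\,(\Pi F)\,e^{\Pi h_K}.\qedhere$$
\end{proof}

\subsection{Transitive groups}

Let $G\subset SO(V)$ be compact and transitive on $S$. Part (2) below is a reformulation of a piece of the exact sequence in \cite{B12}.

\begin{proposition}\label{prop_exact}
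Let $F\in\cA(V)^G$.
\begin{enumerate}
\item $F=\phi^\flat$ for some $\phi\in\Val^G$ if and only if $DF=0$.
\item $\glob\Psi_F=0$ if and only if $F=\dv\eta$ for a $G$-invariant spinor $\eta$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) Necessity follows from Lemma~\ref{lem_closed} and Proposition~\ref{prop_model}. Conversely, let $DF=0$, with $F$ of degree $N-1-j$. Linear functions $f$ satisfy $\Pi f=0$. If $j\geq1$, then
$$\int fF(\Pi h_K)^j=\int h_KF\,\Pi f\,(\Pi h_K)^{j-1}=0.$$
If $j=0$, then $\Psi_F$ is a multiple of the spherical Lebesgue measure. In both cases the centroids vanish. Now apply (c) and average over $G$.

(2) We have $\glob\Psi_F(K)=\int F\phi_K^\flat$, and the $G$-averages of the $\phi_K$ span $\Val^G$. By (1), the kernel of $\glob$ is therefore the annihilator of $\ker D$ in the finite-dimensional space $\cA(V)^G$. On the other hand $\int F\dv\eta=-\frac12\int[DF,\eta]$, and $\int[\cdot,\cdot]$ is nondegenerate on $G$-invariant spinors. So $\ker D$ is the annihilator of the divergences.
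\end{proof}

\begin{remark}
Let $E(K,U)$ be the $G$-average of $1_Ue^{\Pi h_K}$. For $F\in\cA(V)^G$ we have $\Psi_F(K,U)=\int F\,E(K,U)$ and
$$\int_G\Psi_F(K+gL,U\cap gU')\,dg=\int F\,E(K,U)\,E(L,U').$$
Thus $\cA(V)^G$ is the algebra $\Area^{G*}$ that encodes the local additive kinematic formulas \cite{W2,B19}. Our results determine this algebra as well.
\end{remark}

\section{Invariant area measures}\label{sec3}

In this section either $V=\CC^n$, $G=U(n)$ and $r=1$, or $V=\HH^n$, $G=Sp(n)$ and $r=3$. The group $G$ commutes with complex structures $J_1,\dots,J_r$, where $J_1J_2=J_3$ if $r=3$. We complexify whenever this is convenient.

\subsection{The invariant forms}

The elements $\beta^i_a=\langle J_iv,\theta_a\rangle$ and $\omega^i_{ab}=\omega^i_{ba}=\langle J_i\theta_a,\theta_b\rangle$ are $G$-invariant. By \eqref{eq_gauss},
\begin{equation}\label{eq_D}
D_a\beta^i_b=\omega^i_{ab},\qquad D_a\omega^i_{bb'}=-t(\epsilon_{ab}\beta^i_{b'}+\epsilon_{ab'}\beta^i_b).
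\end{equation}
Let $\cB=\RR[t,\omega^i_{ab}]\otimes\Lambda[\beta^i_a]$ be the free algebra on these symbols, with $D_a$ defined by \eqref{eq_D} and $D_at=0$. Put
$$\cA=\cB^{SL_2},\qquad\cV=\{F\in\cA:DF=0\}.$$
The subscript $+$ denotes the ideal of elements of positive degree. The projection $\Av\colon\cB\to\cA$ is the average over $SU(2)$.

We regard $\omega^i$ as the traceless matrix acting on pairs by $(\omega^i\eta)_a=\omega^i_{a1}\eta_2-\omega^i_{a2}\eta_1$. For traceless matrices put $\langle A,A'\rangle=-\frac12\tr AA'$, and note that $[A\eta,\eta']=-[\eta,A\eta']$. For constant $A$ and $\eta$, \eqref{eq_D} becomes
\begin{equation}\label{eq_rules}
D[\beta^i,\eta]=\omega^i\eta,\qquad D\langle\omega^i,A\rangle=-tA\beta^i,\qquad\dv(A\beta^i)=-\langle\omega^i,A\rangle.
\end{equation}
Define
$$\sigma_{ij}=\tfrac12[\beta^i,\beta^j],\qquad s=\tr\sigma,\qquad g_{ij}=\langle\omega^i,\omega^j\rangle,\qquad \tau=t-s,\qquad\Omega^i=\omega^i-\gamma^i.$$
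Here $\gamma^1=0$ if $r=1$. If $r=3$, then $\gamma^3_{ab}=\beta^1_a\beta^2_b+\beta^1_b\beta^2_a$ and cyclically; equivalently, $\langle\gamma^3,A\rangle=-[\beta^1,A\beta^2]$.

Fix a basis $e_1,e_2,e_3$ of $\mathfrak{su}(2)$ with $e_i^2=-1$ and $e_1e_2=e_3$. With sums over $i\le r$, put
$$\zeta=\sum e_i\beta^i,\qquad\kappa=\zeta_1\zeta_2=\tfrac12[\zeta,\zeta],\qquad Q_0=t+\sum\langle\omega^i,e_i\rangle,$$
$$Q=Q_0-\kappa=\tau+\sum\langle\Omega^i,e_i\rangle .$$
Note that $\kappa\zeta=0$ and $\kappa^2=0$.

\begin{proposition}\label{prop_sft}
The map $\cB\to\cF(V)^G$ is surjective. Its kernel is the ideal generated by the $SU(2)$-translates of $Q^n$.
\end{proposition}
\begin{proof}
By transitivity, $\cF(V)^G$ consists of the invariants of the stabilizer in the fiber at $v$. Write $\theta_a=\sum\beta^i_aJ_iv+\theta_a'$, where $\theta'_a$ takes values in the orthogonal complement $V'$ of $v,J_1v,\dots,J_rv$. Then $\tau=\langle\theta_1',\theta_2'\rangle$ and $\Omega^i_{ab}=\langle J_i\theta_a',\theta_b'\rangle$. The stabilizer fixes the $\beta^i_a$ and acts on $V'$ as $U(n-1)$ or $Sp(n-1)$.

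The fundamental theorems for $GL_{n-1}$ and $Sp_{2n-2}$ say that the invariants of vectors (and covectors) are generated by the pairings. The relations are generated by the determinants of order $n$ and the Pfaffians of order $2n$, respectively \cite{DP}. Being multilinear statements, they carry over to anticommuting variables, with alternation replaced by symmetrization \cite{H89}.

For $r=3$ we have $V'_\CC\otimes\CC^2=\CC^{2n-2}\otimes(\CC^2\otimes\CC^2)$. The generators $\tau,\Omega$ span the values of a quadratic form $M(z)$ on $\CC^2\otimes\CC^2$, and the relations are generated by the $M(z)^n$. For $r=1$ they span the values of a bilinear form $M(z,z')$ on $\CC^2\times\CC^2$, and the relations are generated by the $M(z,z')^n$.

Now $Q=\frac12[\theta',(1+\sum J_i\otimes e_i)\theta']$, where the components are paired by the inner product. The operator $1+\sum J_i\otimes e_i$ is $r+1$ times a projection. For $r=3$ its image is $\CC^{2n-2}\otimes z$ with $z$ a nondegenerate tensor, so $Q$ is a nonzero multiple of $M(z)$. For $r=1$, $Q$ is a nonzero multiple of $M(z,z')$, where $z,z'$ are the two eigenvectors of $e_1$. In both cases the orbit of the argument under $SU(2)$ and scalings is Zariski dense.
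\end{proof}

\begin{theorem}\label{thm_model}
Put $\cJ_n=\Av(Q^n\cB)$. Then $\cV_+=\Pi\cA$, and the rules $1\mapsto\vol$ and $\Pi F\mapsto\glob\Psi_F$ define an algebra isomorphism
$$\cV/\Pi\cJ_n\cong\Val^G.$$
Moreover $\Area^G\cong\cA/\cJ_n$, with $\cV$ acting by multiplication. For every odd pair $\eta$ in $\cB$ we have $\Pi\Av\dv\eta=0$.
\end{theorem}
\begin{proof}
Propositions~\ref{prop_model} and~\ref{prop_sft} give $\Area^G\cong\cA/\cJ_n$. The map $\cB\to\cF(V)^G$ is bijective in degrees less than $n$. Taking $n$ large, we deduce from Proposition~\ref{prop_exact} that $\cV_+=\Pi\cA$, and that the kernel of $\Pi$ on $\cA$ consists of the divergences of spinors. This gives the last assertion, because $\Av\dv\eta$ is the divergence of a spinor. It also shows that the map $\cV\to\Val^G$ is well defined for every $n$.

This map is surjective by (b), and by Proposition~\ref{prop_model} the elements of $\cV$ act by multiplication. The map is multiplicative since $\Pi F\cdot\Pi F'=\Pi(\Pi F\cdot F')$ and $\glob$ is a module homomorphism. If $\glob\Psi_F=0$, then Proposition~\ref{prop_exact}(2) gives $F\in\dv\eta+\cJ_n$ for a spinor $\eta$ in $\cB$. Hence $\Pi F\in\Pi\cJ_n$. The converse is clear.
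\end{proof}

\subsection{The basic relations}

Define $f_0=1$ and
$$p_k=(k+1)\Av Q^k,\qquad p^0_k=(k+1)\Av Q_0^k,\qquad f_{k+1}=p^0_{k+1}-tp_k .$$

\begin{lemma}\label{lem_basic}
We have $f_k\in\cV$, $\Pi p^0_k=(k+1)tf_k$ and $\Pi p_k=(k+1)f_{k+1}$. For $F\in\cA$,
\begin{align*}
(k+1)(k+2)\Av(Q^k\kappa)&=f_{k+1}+tp_k-p_{k+1},\\
(k+1)(k+2)\Av(Q^k[\zeta,DF])&=-\{p_k,F\}.
\end{align*}
\end{lemma}
\begin{proof}
By \eqref{eq_rules}, $DQ_0=-t\zeta$ and $\dv\zeta=t-Q_0$. Since $Q^k=Q_0^k-kQ_0^{k-1}\kappa$, we get $\dv(Q_0^k\zeta)=tQ^k-Q_0^{k+1}$. Hence
$$\Pi Q_0^{k+1}=t\big((k+2)Q_0^{k+1}-(k+1)tQ^k\big).$$
Averaging gives $\Pi p^0_{k+1}=(k+2)tf_{k+1}$. As $t$ is not a zero divisor, $f_{k+1}\in\cV$. Applying $\Pi$ to the definition of $f_{k+1}$ now yields $\Pi p_k=(k+1)f_{k+1}$.

The first displayed formula is the average of $Q_0^{k+1}=Q^{k+1}+(k+1)Q^k\kappa$. For the second, use $t\{p_k,F\}=\{p^0_{k+1},F\}$ and $DQ_0^{k+1}=-(k+1)tQ^k\zeta$.
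\end{proof}

\begin{remark}\label{rem_unitary}
Let $r=1$ and $q=g+2t\sigma$. Then $\sigma^2=0$, $\cV=\RR[t,q]$ and $\cA=\cV\oplus\cV\sigma$. The invariants of the circle fixing $e_1$ are generated by $\cA$ and $Q$, so $\cJ_n=(p_k)_{k\geq n}$. Since $\kappa=\sigma$, Lemma~\ref{lem_basic} gives $p_{k+1}\equiv f_{k+1}$ modulo $p_k$. Therefore
$$\Area^{U(n)}\cong\big(\Val^{U(n)}\oplus\Val^{U(n)}\sigma\big)/\langle p_n,\sigma p_n\rangle.$$
With $\Delta=(\lambda-t)^2-q$ we have
$$\sum p_k\lambda^{-k-2}=\big((\lambda-\tau)^2-g\big)^{-1}=\Delta^{-1}-2\lambda\sigma\Delta^{-2}.$$
In the basis $1,-2\sigma$, the elements $p_n$ and $\sigma p_n$ are thus the two relations of \cite{W1}, up to a rescaling of the generators.
\end{remark}

\section{The module of quaternionic area measures}\label{sec4}

From now on $r=3$. The group $GL_3$ acts on the index $i$ and commutes with $D$ and $\Pi$. The factor $Sp(1)$ acts through $SO(3)\subset GL_3$. We identify scalars with scalar matrices. For symmetric $3\times3$ matrices, $X^\#$ is the adjugate and $X\times X'=(X+X')^\#-X^\#-X'^\#$. Thus $1\times X=\tr X-X$, and $\tr(X(X'\times X''))$ is symmetric in its three arguments.

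\subsection{The quaternionic valuation algebra}

Put $\hat\omega^1=\frac12(\omega^2\omega^3-\omega^3\omega^2)$ and cyclically. Further let
\begin{gather*}
w_0=\langle\hat\omega^1,\omega^1\rangle,\qquad\rho=\tfrac12\sum_{\rm cyc}[\beta^1,\omega^3\beta^2],\\
\sigma_X=\tr(X\sigma),\qquad\hat\sigma=\tfrac23\sigma^\#,\qquad\Theta=\sigma_{11}\sigma_{22}\sigma_{33}.
\end{gather*}
From $\sigma_{11}^2=0$ and $\sigma_{12}^2=-\frac12\sigma_{11}\sigma_{22}$ we get $\hat\sigma_{33}=\sigma_{11}\sigma_{22}$. Diagonalizing $X$ and polarizing gives
\begin{equation}\label{eq_sigma}
\sigma_X\sigma_{X'}=\tr\big(\hat\sigma(X\times X')\big),\qquad\sigma_X\hat\sigma=\Theta X.
\end{equation}
By \eqref{eq_rules}, and because $\sum\gamma^i\beta^i=0$,
$$D\sigma_X=\sum X_{ij}\omega^i\beta^j,\qquad Dg=-2tD\sigma,\qquad D\rho=-\sum\hat\omega^i\beta^i,\qquad Dw_0=tD\rho.$$
Hence $\cV$ contains $t$ and the entries of
$$q=g+2t\sigma,\qquad w=w_0-t\rho,\qquad a=\Pi\hat\sigma,\qquad b=\Pi(\rho\sigma),\qquad c=\Pi\Theta,$$
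which have degrees $2,3,3,4,4$. A matrix $A\in GL_3$ sends these to
\begin{equation}\label{eq_GL}
AqA^T,\quad(\det A)w,\quad(\det A)^2A^{-T}aA^{-1},\quad(\det A)AbA^T,\quad(\det A)^2c.
\end{equation}
We also have
\begin{equation}\label{eq_Pi1}
\Pi\sigma=-q,\qquad\Pi\rho=3w.
\end{equation}
Indeed, these hold modulo $t$ by \eqref{eq_rules}. By degree and $GL_3$-weight, the differences have the form $t\sigma_X$ and $\mathrm{const}\cdot t\rho$. Such elements lie in $\cV$ only if they vanish.

We often substitute $\omega^i=x_ie_i$; we call this the \emph{diagonal}. Put $\xi^i=e_i\beta^i$, $\nu_{ij}=\frac12[\xi^i,\xi^j]$ and $\hat x=(x_2x_3,x_3x_1,x_1x_2)$. The matrix $\nu$ satisfies \eqref{eq_sigma} with the same $\Theta$. On the diagonal,
\begin{equation}\label{eq_diag}
\begin{gathered}
\sigma_{ii}=\nu_{ii},\qquad\rho=-\sum_{\rm cyc}x_1\nu_{23},\qquad\zeta=\sum\xi^i,\\
D\sigma_{ii}=x_i\xi^i,\qquad D\rho=-\sum\hat x_i\xi^i.
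\end{gathered}
\end{equation}
The $GL_3(\CC)$-orbit of $(e_1,e_2,e_3)$ is dense. Evaluating there with $X$ diagonal, and using \eqref{eq_sigma} for $\nu$, we obtain
\begin{equation}\label{eq_cubic}
\rho\hat\sigma=0,\qquad\rho^2\sigma=-\tfrac12\Theta q,\qquad\rho^3=-\tfrac32\Theta w.
\end{equation}

The \emph{slice} is obtained by setting $x=(1,1,1)$ and $\zeta=0$. It is preserved by the subgroup $\Gamma\cong SU(2)$ of $SU(2)\times SO(3)$ that fixes $Q_0$.

\begin{lemma}\label{lem_slice}
A $GL_3$-stable subspace of $\cV$ that vanishes on the slice is zero.
\end{lemma}
\begin{proof}
Otherwise, after dividing by a power of $t$, we may assume that the subspace is nonzero modulo $t$. Modulo $t$, the equation $DF=0$ says that $F$ is invariant under $\beta^i\mapsto\beta^i+\omega^i\eta$. At $\omega^i=e_i$ this substitution replaces $\zeta$ by $\zeta-3\eta$. So the subspace vanishes at $t=0$, $\omega^i=e_i$ for all $\beta$. By $GL_3$-stability it vanishes modulo $t$, a contradiction.
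\end{proof}

\begin{theorem}\label{thm_V}
The algebra $\cV$ is a free $\RR[t,q]$-module with basis $1,w,a_{ij},b_{ij},c,cw$. It is generated by $t,q,w,a,b,c$ subject to the following relations, in which $X,X'$ range over symmetric matrices:
\begin{equation}\label{eq_V}
\begin{gathered}
w^2=\det q+t\tr(qa)-\tfrac92t^2c,\qquad wa=-q\times b,\\
wb=qaq-\tfrac12\tr(qa)\,q+tcq,\qquad ca=cb=0,\qquad c^2=0,\\
\tr(Xa)\tr(X'a)=-c\tr\big(q(X\times X')\big),\qquad\tr(Xa)\tr(X'b)=cw\tr(XX'),\\
\tr(Xb)\tr(X'b)=c\big(\tr(qXqX')-\tfrac12\tr(qX)\tr(qX')\big).
\end{gathered}
\end{equation}
Moreover,
\begin{equation}\label{eq_Pi2}
\Pi\rho^2=\tfrac{15}2tc-\tr(qa).
\end{equation}
\end{theorem}
\begin{proof}
By \eqref{eq_GL}, all the identities are $GL_3$-covariant, so it suffices to verify them on the slice. There $Ds=D\rho=0$, $\{\sigma_{11},\sigma_{22}\}=2\nu_{12}=2\sigma_{33}-s$ and $\rho=s/2$. Four odd variables remain. By $\Gamma$-invariance, $\hat\sigma$ is the scalar $\vartheta=\sigma_{11}\sigma_{22}\neq0$. Therefore
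$$\sigma_X\sigma_{X'}=\vartheta(\tr X\tr X'-\tr XX'),$$
and in particular
$$s\sigma=2\vartheta,\qquad s^2=6\vartheta,\qquad\sigma^2=-\vartheta,\qquad\sigma^\#=\tfrac32\vartheta.$$
Apply \eqref{eq_leibniz} and \eqref{eq_Pi1} to $\sigma_{11}\sigma_{22}$, $\rho\sigma$, $s\hat\sigma=\Theta$ and $\rho^2$. This gives
\begin{equation}\label{eq_slice}
\begin{gathered}
q=1+2t\sigma,\qquad w=1-\tfrac12ts,\qquad a=3\sigma-2s-5t\vartheta,\\
b=3\sigma-\tfrac12s-6t\vartheta,\qquad c=-9\vartheta,\qquad\Pi\rho^2=3s-\tfrac{21}2t\vartheta.
\end{gathered}
\end{equation}
Multiplying out, we find
\begin{gather*}
w^2=1-ts+\tfrac32t^2\vartheta,\qquad\det q=1+2ts+18t^2\vartheta,\qquad\tr(qa)=-3s-57t\vartheta,\\
wa=-q\times b=3\sigma-2s-2t\vartheta,\qquad wb=3\sigma-\tfrac12s-\tfrac{15}2t\vartheta,\\
qaq=3\sigma-2s-33t\vartheta,\qquad\tr(qa)\,q=-3s-69t\vartheta.
\end{gather*}
The last three left-hand sides in \eqref{eq_V} equal $9\vartheta\tr(X\times X')$, $-9\vartheta\tr XX'$ and $9\vartheta(\frac12\tr X\tr X'-\tr XX')$. This proves \eqref{eq_V} and \eqref{eq_Pi2}. The relations show that the algebra they define is spanned over $\RR[t,q]$ by the sixteen listed elements.

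These elements are independent in $\cV$. It is enough to see this modulo $t$, where $q=g$ has algebraically independent entries. The pairs $(1,w)$, $(a,b)$, $(c,cw)$ then have degrees $0,2,4$ in $\beta$. The two members of each pair have opposite parity in $\omega$. By \eqref{eq_slice}, $c\neq0$, and the six entries of $a$, as well as those of $b$, are linearly independent at $\omega^i=e_i$. The same then holds at every point of the dense orbit, and independence follows.

The span of the sixteen elements thus has Hilbert series
$$\frac{1+7x^3+7x^4+x^7}{(1-x)(1-x^2)^6}=\frac{x^4-3x^3+6x^2-3x+1}{(1-x)^7(1+x)^3}.$$
By \cite[Theorems 1.1 and 1.2]{B12}, the coefficient of $x^k$ is $\dim\Val_k^{Sp(n)}$ for $n\ge k$. By (a) and Theorem~\ref{thm_model}, this is the dimension of $\cV$ in degree $k$. Hence the span is all of $\cV$.
\end{proof}

\subsection{Invariants of $Sp(1)$}

Put $\cV'=\cV^{SO(3)}$, $\cA'=\cA^{SO(3)}$ and
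\begin{gather*}
u=\tr q,\qquad d=u^2-4\tr q^\#,\qquad a_0=\tr a,\qquad b_0=\tr b,\\
a_1=\tr(qa),\qquad m=\tr(q\sigma),\qquad\cP=\RR[t,u,w,d].
\end{gather*}
Taking traces in \eqref{eq_V} gives \eqref{eq_ten} and
\begin{equation}\label{eq_traces}
\tr(qb)=wa_0+ub_0,\qquad\tr(q^2a)=wb_0+\tfrac12ua_1-tuc,\qquad2\tr(q^\#b)=-wa_1.
\end{equation}

\begin{proposition}\label{prop_V'}
The algebra $\cV'$ is free over $\cP$ with basis $1,a_0,b_0,a_1,c$. Its defining relations are \eqref{eq_ten}.
\end{proposition}
\begin{proof}
The symmetric-matrix-valued covariants of $q$ are generated by $1,q,q^2$. By Theorem~\ref{thm_V}, $\cV'$ is therefore generated by $t,u,d,\det q,w,c$ and the $\tr(q^ja)$, $\tr(q^jb)$ with $j\le2$. The $\cP$-span of the five elements is a subalgebra by \eqref{eq_ten}. It contains all these generators by \eqref{eq_V} and \eqref{eq_traces}. It is free because the Hilbert series of $\cV'$ is $(1+x^3+2x^4+x^5)/\prod_{i=1}^4(1-x^i)$, by \cite[Theorem 1.2]{B12}.
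\end{proof}

Let $\cN$ be the $14$-dimensional algebra generated by the $\nu_{ij}$. It has basis $1,\nu_{ij},\hat\nu_{ij},\Theta$, and its multiplication is given by \eqref{eq_sigma}. Write $\nu(x,x')=\sum x_ix'_j\nu_{ij}$. Let $W\cong S_4$ be the group of permutations with an even number of sign changes. It acts on $x$ as on a vector and on $\nu$ as on a quadratic form. The following analog of Chevalley's restriction theorem makes the $\cV'$-module $\cA'$ explicit.

\begin{proposition}\label{prop_A'}
Restriction to the diagonal is an isomorphism
$$\cA'\cong(\RR[t,x_1,x_2,x_3]\otimes\cN)^W.$$
Under it, $s=\tr\nu$, $\rho=-\sum_{\rm cyc}x_1\nu_{23}$, $m=\sum x_i^2\nu_{ii}-ts^2$, and
\begin{align*}
u&=|x|^2+2ts,& d&=|x|^4-4|\hat x|^2-4t(us-2m)+8t^2s^2,\\
w&=x_1x_2x_3-t\rho,& b_0&=-2\nu(x,\hat x)+3ws-u\rho-ts\rho,\\
a_0&=\nu(x,x)-us-\tfrac12ts^2,& a_1&=-2\nu(\hat x,\hat x)-6w\rho+t\rho^2+\tfrac{15}2tc,\\
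c&=sa_0+\tfrac12us^2+\tfrac16ts^3.
\end{align*}
A basis of $\cA'$ over $\cP$ consists of $1$, $s^3$ and the elements $F$ and $sF$ with $F\in\{s,\rho,m,a_0,b_0,a_1\}$.
\end{proposition}
\begin{proof}
The formulas for $m,u,w,d$ follow from the definitions and $\tr\sigma^\#=\frac34s^2$. The others follow from \eqref{eq_leibniz} and \eqref{eq_diag}, applied to $\Pi s^2=2a_0$, $\Pi(s\rho)=b_0$, $\Pi s^3=6c$ and \eqref{eq_Pi2}.

Restriction is injective by the singular value decomposition. The subgroup of $SU(2)\times SO(3)$ fixing the diagonal pointwise acts by $\xi^i\mapsto\pm\xi^i$ and $\xi^i\mapsto\pm e_j\xi^i$, with signs independent of $i$. Its invariants in $\Lambda[\xi]$ are the $SL_2$-invariants, because only irreducible representations of dimension at most $4$ occur. The normalizer of the diagonal induces $W$. So the image lies in the stated algebra.

It remains to show that the fourteen elements form a basis of that algebra over $\cP$, and we may do so modulo $t$. Then $\cP$ becomes $\RR[x]^W$. Put
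$$\sd_j=\sum x_i^j\nu_{ii},\qquad\so_j=\sum_{\rm cyc}x_1^j\nu_{23},\qquad\hat\so=\sum_{\rm cyc}x_2x_3\nu_{23}.$$
In an invariant that is linear in $\nu$, the coefficient of $\nu_{11}$ is an $\RR[x]^W$-combination of $1,x_1^2,x_1^4$. The coefficient of $\nu_{23}$ is a combination of $x_1,x_2x_3,x_1^3$. Hence $\sd_0,\sd_2,\sd_4,\so_1,\hat\so,\so_3$ form a basis of these invariants. Modulo $\cP_+$,
$$s\equiv\sd_0,\quad\rho\equiv-\so_1,\quad m\equiv\sd_2,\quad a_0\equiv\sd_2+2\hat\so,\quad b_0\equiv2\so_3,\quad a_1\equiv-2\sd_4.$$
By \eqref{eq_sigma}, multiplication by $s$ maps the linear part of $\cN$ isomorphically onto the quadratic part, and $s^3=6\Theta$.
\end{proof}

\subsection{The main theorems}

Let $\lambda$ be an indeterminate. Put $y=\lambda-t$ and
\begin{gather*}
\Delta=y^4-2uy^2-8wy+d,\qquad Y=y^2+u-2q,\qquad U=\sigma_Y-2y\rho,\\
H=\Delta^{-1/2}-4(ya_0-b_0)\Delta^{-3/2}+12tc\,(y^3+2uy+4w)\Delta^{-5/2}.
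\end{gather*}
Everything is expanded in powers of $1/\lambda$, with $\Delta^{-1/2}=\lambda^{-2}+\cdots$. Define
\begin{align*}
\Phi_0&=\lambda\Delta^{-1/2}-tH,\\
\Phi_1&=qH+2\lambda(a\times Y-2yb-4tc)\Delta^{-3/2}-12\lambda tc\,(Y^\#-y^2q)\Delta^{-5/2},\\
\Phi_2&=aH-2\lambda c\,Y\Delta^{-3/2},\\
\Phi_3&=3wH-2\lambda\big((y^2-u)b_0+2ya_1-2wa_0-15tcy\big)\Delta^{-3/2}\\
&\qquad+12\lambda tcy\,(uy^2-3wy-d)\Delta^{-5/2}.
\end{align*}
The series $\Phi_1$ and $\Phi_2$ are matrices. Their traces are
\begin{align*}
\tr\Phi_1&=uH+4\lambda(a_0y^2-b_0y+a_1-6tc)\Delta^{-3/2}-12\lambda tc\,(3y^4+uy^2-d)\Delta^{-5/2},\\
\tr\Phi_2&=a_0H-2\lambda c\,(3y^2+u)\Delta^{-3/2}.
\end{align*}
For a triple $\omega$ of traceless matrices, with associated $g$ and $w_0$, let
$$\ch(y,\omega)=(y^2-\tr g)^2-8w_0y-4\tr g^\#.$$
The Lie algebra $\mathfrak{gl}_3$ acts on $\cV$ by the derivations obtained from \eqref{eq_GL}.

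\begin{theorem}\label{thm_sp}
Let $n\ge1$.
\begin{enumerate}
\item $\Val^{Sp(n)}\cong\cV/I_n$. The ideal $I_n$ is generated by the elements $E_1\cdots E_l\,\varphi$, where $l\geq0$, $E_i\in\mathfrak{gl}_3$, and $\varphi$ is the coefficient of $\lambda^{-j}$, $j\geq n+2+l$, in $\Phi_0$ or in an entry of $\Phi_1$ or $\Phi_2$.
\item $\Area^{Sp(n)}\cong\cA/\cJ_n$. The ideal $\cJ_n$ is generated by the Taylor coefficients of order $n$ in $z$, and of any order in the $3\times3$ matrices $A$ and $B$, of
$$\ch\big(1-z\tau,\,(z+A)\Omega+B\gamma\big)^{-1/2}.$$
\item The module $\Area^{Sp(n)}$ has $35$ generators. If $n\geq4$, no fewer suffice.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm_spsp}
Let $n\geq1$ and $G=Sp(n)Sp(1)$.
\begin{enumerate}
\item $\Val^G\cong\cV'/I_n'$. The ideal $I_n'$ is generated by the coefficients of $\lambda^{-j}$, $j\geq n+2$, in $\Phi_0$, $\tr\Phi_1$, $\tr\Phi_2$ and $\Phi_3$. Those of degree at most $n+8$ suffice.
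\item $\Area^G\cong(\Val^G\otimes_{\cV'}\cA')/(p_n,p_{n+1},p_{n+2},p_{n+3})$, where
\begin{equation}\label{eq_pseries}
\sum_{k\ge0}p_k\lambda^{-k-2}=H+\frac\lambda t\Big((\Delta+4tU-8t^2s^2)^{-1/2}-\Delta^{-1/2}\Big).
\end{equation}
\item The module $\Area^G$ is generated by $1,s,\rho,s^2,m,s\rho,s^3,sm$. If $n\geq5$, no fewer elements suffice.
\end{enumerate}
\end{theorem}

For example, the first relation in either case is $f_{n+1}=0$, where
$$f_2=t^2+u,\qquad f_3=t^3+3tu+4w.$$
For $Sp(2)Sp(1)$ the relations reduce the dimensions $4,8,11$ of $\cV'$ in degrees $3,4,5$ to $3,5,3$, in agreement with \cite{B12,BS}.

\subsection{The generating series}

The mean of $(y-M)^{-2}$ over $S^3$, for a quadratic form $M$ on $\RR^4$, equals $\det(y-M)^{-1/2}$. Consider the quadratic form $h\mapsto\sum\langle\omega^i,he_ih^{-1}\rangle$ on $SU(2)=S^3$. On the diagonal its eigenvalues are the sums $\pm x_1\pm x_2\pm x_3$ with an even number of minus signs. So its characteristic polynomial is $\ch(y,\omega)$, and
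\begin{equation}\label{eq_mean}
\Av\Big(y-\sum\langle\omega^i,e_i\rangle\Big)^{-2}=\ch(y,\omega)^{-1/2}.
\end{equation}
The same holds with $\omega$ replaced by any triple of linear combinations of the $\omega^i$ and $\gamma^i$.

\begin{lemma}\label{lem_series}
Formula \eqref{eq_pseries} holds. If $P(\lambda)$ denotes its left-hand side, then
$$\Phi_0=\sum f_k\lambda^{-k-1},\qquad\Phi_1=-\Pi(\sigma P),\qquad\Phi_2=\Pi(\hat\sigma P),\qquad\Phi_3=\Pi(\rho P).$$
\end{lemma}
\begin{proof}
Substituting $g=q-2t\sigma$ and $w_0=w+t\rho$ gives $\ch(y,\omega)=\Delta+4tU-8t^2s^2$. By \eqref{eq_mean}, $\sum p_k^0\lambda^{-k-2}=\Delta^{-1/2}+tR$, where
$$R=(4ts^2-2U)\Delta^{-3/2}+(6tU^2-24t^2s^2U)\Delta^{-5/2}-20t^2U^3\Delta^{-7/2}.$$
The expansion stops because there are only six odd variables.

The map $\Pi$ is $\cV$-linear. Its values on all monomials in $\sigma$ and $\rho$ are given by the definitions of $a,b,c$ together with \eqref{eq_sigma}, \eqref{eq_Pi1}, \eqref{eq_cubic} and \eqref{eq_Pi2}. Note that
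$$\tr(Yq)=uy^2-d,\qquad c\det Y=c\,(y^6+uy^4-dy^2-ud-8w^2).$$
Write $\partial=\partial/\partial\lambda$. Using \eqref{eq_traces}, we obtain
\begin{gather*}
\Pi U=\Delta-\tfrac14y\,\partial\Delta,\qquad\Pi s^2=2a_0,\qquad\Pi(s^2U)=2c\,(3y^2+u),\\
\Pi U^2=(y\,\partial\Delta-2\Delta)a_0-b_0\,\partial\Delta+(30y^2-8u)tc,\\
\Pi U^3=6c\,(y^6+2wy^3-ud-8w^2).
\end{gather*}
In $\Delta^{-1/2}+\Pi R$, the terms free of $a_0,b_0,c$ therefore add up to $-\partial(y\Delta^{-1/2})$. The terms in $a_0,b_0$ add up to $-4t\,\partial\big((ya_0-b_0)\Delta^{-3/2}\big)$. The terms in $c$ add up to
\begin{multline*}
t^2c\big((36y^2-96u)\Delta-120(y^6+2wy^3-ud-8w^2)\big)\Delta^{-7/2}\\
=12t^2c\,\partial\big((y^3+2uy+4w)\Delta^{-5/2}\big).
\end{multline*}
So the total is $-\partial\Phi_0$. By Lemma~\ref{lem_basic} it is also $\sum(k+1)f_k\lambda^{-k-2}$, which proves the formula for $\Phi_0$.

The definition of $f_k$ now gives $tP=\lambda(\Delta^{-1/2}+tR)-\Phi_0$, that is, $P=H+\lambda R$. This is \eqref{eq_pseries}. For $F\in\cA$ it follows that $\Pi(FP)=H\,\Pi F+\lambda\,\Pi(FR)$. It remains to insert
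\begin{gather*}
\Pi(\sigma U)=a\times Y-2yb,\qquad\Pi(\sigma s^2)=2c,\qquad\Pi(\sigma U^2)=2c\,(Y^\#-y^2q),\\
\Pi(\hat\sigma U)=cY,\qquad\Pi(\rho U)=(y^2-u)b_0+2ya_1-2wa_0-15tcy,\\
\Pi(\rho s^2)=0,\qquad\Pi(\rho U^2)=2cy\,(uy^2-3wy-d).\qedhere
\end{gather*}
\end{proof}

\subsection{Proof of Theorem~\ref{thm_sp}}

Write $\langle F\rangle_k=\Pi\Av(Q^kF)$. Let $L_j$ be the derivation of $\cB$ given by $e_j\in\mathfrak{su}(2)$. Thus $L_j\beta^i=e_j\beta^i$, $L_j\omega^i=e_j\omega^i-\omega^ie_j$ and $\Av\circ L_j=0$.

\begin{lemma}\label{lem_parts}
If $\eta=s^pe_i\beta^l$, then $\langle2\dv\eta-k[\zeta,\eta]\rangle_k=0$.
\end{lemma}
\begin{proof}
By \eqref{eq_rules}, $D\kappa=-\sum\omega^ie_i\zeta$. Also $\sum\omega^ie_i=t-Q_0+\frac12\sum(L_jQ_0)e_j$. Hence
$$DQ=-Q_0\zeta+\tfrac12\sum(L_jQ_0)e_j\zeta.$$
Since $\sum_je_je_ie_j=e_i$, we have $\sum e_jL_j\zeta=\zeta$ and $\sum e_jL_j\eta=\eta$. The first identity gives $\sum(L_j\kappa)e_j\zeta=-\kappa\zeta=0$, so $Q_0$ may be replaced by $Q$ in the last display. Together the two identities give $\sum L_j[e_j\zeta,\eta]=0$. Therefore
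$$2\dv(Q^k\eta)=Q^k\big(2\dv\eta-k[\zeta,\eta]\big)+\tfrac12\sum L_j\big(Q^k[e_j\zeta,\eta]\big).$$
Now apply $\Pi\Av$ and use Theorem~\ref{thm_model}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_sp}]
(1) We must show that $I_n=\Pi\cJ_n$. By Lemmas~\ref{lem_basic} and~\ref{lem_series}, the coefficients of $\lambda^{-k-2}$ in $\Phi_0,\Phi_1,\Phi_2$ are nonzero multiples of $\langle1\rangle_k$, $\langle\sigma\rangle_k$, $\langle\hat\sigma\rangle_k$. For $E\in\mathfrak{gl}_3$,
\begin{equation}\label{eq_E}
E\langle F\rangle_{k+1}=(k+1)\langle F\cdot EQ\rangle_k+\langle EF\rangle_{k+1}.
\end{equation}
Hence $E\,\Pi\cJ_{k+1}\subset\Pi\cJ_k$, and $I_n\subset\Pi\cJ_n$ follows.

Call $F\in\cB$ \emph{good} if $\langle F\rangle_k\in I_k$ for all $k\geq1$. We show by induction on the degree that every $F$ is good. Odd elements, $1$, and the entries of $\sigma$ and $\hat\sigma$ are good. Suppose that all elements of degree less than $e$ are good. We have $I_{k+1}\subset I_k$ and $EI_{k+1}\subset I_k$. So by \eqref{eq_E}, every element of degree $e$ in the ideal generated by $t$ and the $EQ$ is good.

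For the elementary matrices, $EQ=\langle\omega^l,e_i\rangle-[\zeta,e_i\beta^l]$. Modulo this ideal we therefore have
$$\omega^l_{ab}\equiv-\zeta_a\beta^l_b-\zeta_b\beta^l_a,\qquad Ds=\sum\omega^l\beta^l\equiv-3s\zeta.$$
In particular, it suffices to treat $F\in\Lambda[\beta]$. For $\eta=s^pe_i\beta^l$ we get
$$2\dv\eta=[Ds^p,e_i\beta^l]-2s^p\langle\omega^l,e_i\rangle\equiv-(3p+2)[\zeta,\eta].$$
As $k+3p+2\neq0$, Lemma~\ref{lem_parts} shows that $s^p[\zeta,e_i\beta^l]$ is good whenever it has degree $e$.

These elements, together with $1,\sigma,\hat\sigma$, span the even part of $\Lambda[\beta]$. Indeed, $\Lambda^2$ is spanned by the entries of $\sigma$ and the $\gamma^i$, and
$$[\zeta,e_i\beta^l]=2\sigma_{il}+\delta_{il}\sum_j\langle\gamma^j,e_j\rangle-\langle\gamma^i,e_l\rangle.$$
Moreover $\Lambda^4=s\Lambda^2$ because $s$ is a symplectic form, and $\Lambda^6$ is spanned by $s^2\kappa=6\Theta$. This completes the induction.

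(2) By \eqref{eq_mean}, the given function equals
$$\Av\Big(1-zQ-\sum A_{ij}\langle\Omega^j,e_i\rangle-\sum B_{ij}\langle\gamma^j,e_i\rangle\Big)^{-2}.$$
Its coefficients of order $n$ in $z$ are nonzero multiples of the $\Av(Q^nF)$, where $F$ runs through the monomials in the components of $\Omega$ and $\gamma$. These monomials span the even part of $\cB$ over $\cA$.

(3) We compute $\cA/\cV_+\cA$. The $SL_2$-invariants of $\omega$ are generated by $g$ and $w_0$. The $\mathfrak{sl}_2$-valued covariants are minimally generated by the $\omega^j$ and $\hat\omega^j$. Hence $\cA/(t,q,w)$ has dimension $50$. A basis consists of the $14$ elements $1,\sigma_{ij},\hat\sigma_{ij},\Theta$ and the $36$ elements
$$\langle\gamma^i,\omega^j\rangle,\qquad\langle\gamma^i,\hat\omega^j\rangle,\qquad s\langle\gamma^i,\omega^j\rangle,\qquad s\langle\gamma^i,\hat\omega^j\rangle.$$
In this quotient all terms of degree at least $3$ in $\omega$ vanish, so $b=0$. By \eqref{eq_leibniz}, $a_{33}=\langle\gamma^3,\hat\omega^3\rangle$. The ideal generated by $a$ and $c$ is thus the sum of the six-dimensional span of the $a_{ij}$ and a subspace of the span of the $s\langle\gamma^i,\hat\omega^j\rangle$.

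The latter span is isomorphic to $\operatorname{End}\RR^3$ as an $SL_3$-module, and $\sigma_{33}a_{33}$ corresponds to a nonzero multiple of a diagonal matrix unit. Such an element generates $\operatorname{End}\RR^3$, so the subspace is the whole span. Therefore $\dim\cA/\cV_+\cA=50-6-9=35$. This quotient lives in degrees at most $3$, while $\cJ_n$ begins in degree $n$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm_spsp}}

The group $\Gamma$ fixes $Q$, $\kappa$ and $[\zeta,DF]$ for $F\in\cA'$. Together with $SU(2)$ it generates $SU(2)\times SO(3)$. Hence $\cJ_n':=\cJ_n\cap\cA'$ equals $\Av(Q^n\cB^\Gamma)$. By Theorem~\ref{thm_model},
$$\Area^G\cong\cA'/\cJ_n',\qquad\Val^G\cong\cV'/\Pi\cJ_n'.$$
Let $\mathfrak b$ be the set of $\Gamma$-invariants in the ideal $(Q,L_1Q,L_2Q,L_3Q)$.

\begin{lemma}\label{lem_span}
$\cB^\Gamma=\spn\{1,s,\rho,s^2\}+\cV'_+\cB^\Gamma+\cA'\kappa+\cA'[\zeta,D\cA']+\mathfrak b$.
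\end{lemma}
\begin{proof}
We work modulo $t$. Then the first four summands are graded by the degree in $\beta$. Up to terms of higher degree in $\beta$, the elements $Q$ and $L_jQ$ are the trace and the skew part of the matrix $(\langle\omega^i,e_j\rangle)$. By descending induction on the degree in $\beta$, we may drop $\mathfrak b$ and assume instead that this matrix is symmetric and traceless.

As in Proposition~\ref{prop_A'}, restriction to the diagonal embeds the resulting algebra of $\Gamma$-invariants in
$$\big(\CC[x]/(x_1+x_2+x_3)\otimes\cN\big)^{S_3}.$$
It suffices to find elements of the right-hand side of the lemma that span this algebra modulo $u$ and $w$. There $x_2x_3=x_1^2$ and $x_1^3=0$. The invariants linear in $\nu$ are spanned by the $\sd_j$ and $\so_j$ with $j\le2$, and \eqref{eq_diag} gives
\begin{align*}
s&=\sd_0,&\rho&=-\so_1,&a_0&=\sd_2+2\so_2,\\
\kappa&=\sd_0+2\so_0,&[\zeta,Ds]&=2(\sd_1-\so_1),&[\zeta,D\rho]&=-2(\sd_2-\so_2).
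\end{align*}
So these six elements span the linear part, and their products with $s$ span the quadratic part. The element $s^2\kappa$ spans the cubic part. All of these visibly lie in the right-hand side, except $s\rho$.

Let $O$ be the symmetric matrix with zero diagonal and $O_{23}=x_1$ cyclically, and let $X=\operatorname{diag}(x)$. By \eqref{eq_sigma}, the elements $s\rho$, $\kappa\rho$ and $s[\zeta,Ds]$ are the traces of $\hat\nu$ against $\frac12O$, $X+O$ and $O-2X$. Hence $6s\rho=2\kappa\rho+s[\zeta,Ds]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_spsp}]
By Lemmas~\ref{lem_basic} and~\ref{lem_series}, $I_n'$ is generated by the $\langle F\rangle_k$ with $k\geq n$ and $F\in\{1,s,\rho,s^2\}$. Thus $I_n'\subset\Pi\cJ_n'\subset\cJ_n'$. Put $\mathcal I=I_n'\cA'+(p_k)_{k\geq n}$, so that $\mathcal I\subset\cJ_n'$.

For $F\in\mathfrak b$ of degree $e$ we have
\begin{equation}\label{eq_lower}
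\Av(Q^kF)=\Av(Q^{k+1}F')\quad\text{for some $F'\in\cB^\Gamma$ of degree $e-1$.}
\end{equation}
This follows from $(k+1)\Av(Q^k(L_jQ)F_j)=-\Av(Q^{k+1}L_jF_j)$ after averaging over $\Gamma$. We also record that, for $F_2\in\cA'$,
\begin{equation}\label{eq_bracket}
\{p_k,F_2\}=\Pi(p_kF_2)-F_2\,\Pi p_k-p_k\,\Pi F_2+tp_kF_2 .
\end{equation}

(1) We prove $\langle F\rangle_k\in I_n'$ for all $k\geq n$ and $F\in\cB^\Gamma$, by induction on the degree $e$ of $F$. Consider the summands in Lemma~\ref{lem_span}. The first is covered by the definition of $I_n'$, the second by induction, and the last by \eqref{eq_lower}.

Let $F=F_1\kappa$ with $F_1\in\cA'$. By Lemma~\ref{lem_basic}, $\langle F\rangle_k$ is a multiple of
$$f_{k+1}\,\Pi F_1+t\,\Pi(F_1p_k)-\Pi(F_1p_{k+1}).$$
Let $F=F_1[\zeta,DF_2]$ with $F_1,F_2\in\cA'$. By Lemma~\ref{lem_basic} and \eqref{eq_bracket}, $\langle F\rangle_k$ is a multiple of
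$$\Pi F_1\,\Pi(F_2p_k)-\Pi(F_1F_2)\,\Pi p_k-\Pi F_2\,\Pi(F_1p_k)+t\,\Pi(F_1F_2p_k).$$
In both cases the cofactors of $p_k$ and $p_{k+1}$ have degree less than $e$, so all terms lie in $I_n'$. Thus $I_n'=\Pi\cJ_n'$.

(2) By (1), Lemma~\ref{lem_basic} and \eqref{eq_bracket}, the elements $\Av(Q^k\kappa)$ and $\Av(Q^k[\zeta,DF_2])$ lie in $\mathcal I$ for $k\geq n$. The same induction, using Lemma~\ref{lem_span} and \eqref{eq_lower}, gives $\cJ_n'=\mathcal I$.

By \eqref{eq_mean}, $\sum p_kz^k=\ch(1-z\tau,z\Omega)^{-1/2}$ is the inverse square root of a quartic polynomial in $z$ with constant term $1$. Its logarithmic derivative shows that each $p_k$, $k\geq4$, lies in the ideal of $\cA'$ generated by its four predecessors. Hence $\cJ_n'=I_n'\cA'+(p_n,\dots,p_{n+3})$, which is the assertion.

(3) By Proposition~\ref{prop_A'}, the eight elements generate $\cA'$ over $\cV'$. They have degree at most $4$. In these degrees and modulo $\cP_+\cA'$, the ideal $\cV_+'\cA'$ is spanned by $a_0$, $b_0$, $sa_0$ and $c\equiv sa_0$. So the eight elements are a basis of $\cA'/\cV_+'\cA'$. For $n\geq5$ the ideal $\cJ_n'$ does not meet these degrees.

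Finally, (2) and (3) show that $I_n'=\Pi\cJ_n'$ is spanned modulo $\cV_+'I_n'$ by the $\Pi(Fp_k)$ with $k\le n+3$ and $\deg F\le4$. These have degree at most $n+8$, which proves the last claim in (1).
\end{proof}

\end{document}
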